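# Motives of Hitchin fibres for the groups GL(n) and SL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a curve over a finite field. We prove that every Hitchin fibre for $\mathrm{GL}(n)$ or $\mathrm{SL}(n)$ with reduced spectral curve has, geometrically, the rational motive of an abelian variety tensored with a sum of shifted Tate motives. Hence Frobenius acts semisimply on its cohomology, with characteristic polynomials independent of $\ell$ in each degree. Nothing is assumed about the characteristic or the singularities. The main step is local: all affine Springer fibres and affine Lusztig varieties of regular semisimple elements of $\mathrm{GL}(n)$ over $k((x))$ have mixed Tate motives. We also show that the Betti numbers of these Springer fibres depend only on a Newton tree, and not on the ground field. The tools are Deligne–Lusztig reduction and a change of uniformizer.

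## 1. Introduction

### 1.1. Cohomology of Hitchin fibres

**1.1.1.** Fix a finite field $\mathbb F_q$ of characteristic $p$, a smooth projective geometrically connected curve $C$ over it, a divisor $D$ on $C$, and coprime integers $n\ge1$ and $e$. Let $M$ be the moduli space of stable Hitchin bundles $(\mathcal E,\theta:\mathcal E\to\mathcal E(D))$ of rank $n$ and degree $e$. The characteristic polynomial of $\theta$ defines the Hitchin morphism
$$f:M\to\mathcal A=\bigoplus_{i=1}^nH^0(C,\mathcal O_C(iD)).$$

For $a\in\mathcal A(\overline{\mathbb F}_q)$, let $M_a$ be the fibre, $Z_a\to C$ the spectral curve and $\tilde Z_a$ its normalization. For a line bundle $\beta$ of degree $e$, let $N_a^\beta\subset M_a$ be the locus $\det\mathcal E\simeq\beta$. When $a$ has trace zero, this is a Hitchin fibre for $\mathrm{SL}(n)$. We write $\mathrm{Prym}_a$ for the reduced identity component of the kernel of the norm $\mathrm{Jac}(\tilde Z_a)\to\mathrm{Jac}(C)$.

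**1.1.2.** Much is known about the total spaces. For $\deg D>2g_C-2$, their points are counted in [MO] for $\mathrm{GL}(n)$ and, in large characteristic, in [Ch] for $\mathrm{SL}(n)$. For the canonical divisor, the motive of $M$ is built from that of $C$ [HPL].

The count in [Ch] rests on a comparison of fibres, whose numbers of points are orbital integrals. As in [Ng], this comparison holds up to semisimplification. The fibres are very singular, and three basic questions about them have, to my knowledge, remained open.

- Which motives occur in them?
- Does Frobenius act semisimply on their cohomology, as the general conjecture of [dCHL] predicts?
- Are their Betti numbers independent of $\ell$?

We answer these for all reduced spectral curves, hence for all regular semisimple terms of the trace formula. Write $\mathbf M(Y)$ for the motive with rational coefficients of a projective variety $Y$ over $\overline{\mathbb F}_q$.

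**Theorem 1.1.** *Suppose that $Z_a$ is reduced. There are finite sums $T,T'$ of motives $\mathbb Q(i)[j]$ such that*
$$\mathbf M(M_a)\simeq\mathbf M(\mathrm{Jac}\,\tilde Z_a)\otimes T,\qquad \mathbf M(N_a^\beta)\simeq\mathbf M(\mathrm{Prym}_a)\otimes T'.$$

A character $\chi$ of $\mathrm{Jac}(C)(\mathbb F_q)$ defines, through the Lang isogeny and the determinant, a rank one local system $\mathcal L_\chi$ on $M$, as in [Ch].

**Corollary 1.2.** *Suppose moreover that $a$ and $\beta$ are defined over $\mathbb F_q$. Let $\ell\ne p$, and let $Y$ be $M_a$ or $N_a^\beta$.*

1. *Frobenius acts semisimply on each $H^j(Y,\mathbb Q_\ell)$ and each $H^j(M_a,\mathcal L_\chi)$.*
2. *Its characteristic polynomial on $H^j(Y,\mathbb Q_\ell)$ has integer coefficients and does not depend on $\ell$.*

**1.1.3.** These results come from a local theorem. Let $k$ be any algebraically closed field, and put $\mathcal O=k[[x]]$ and $F=k((x))$. Let $\gamma\in\mathfrak{gl}_n(F)$ have squarefree characteristic polynomial. Wild ramification and inseparability are allowed.

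The affine Springer fibre $\mathrm{Sp}_\gamma$ is the ind-variety of lattices in $F^n$ stable under $\gamma$. Stable chains of lattices give its parahoric variants. For invertible $\gamma$, the affine Lusztig variety $X_w(\gamma)$ consists of the complete chains $L$ such that $(L,\gamma L)$ has relative position $w$.

We call an ind-variety *Tate* if its Borel–Moore motive lies in the localizing category generated by the $\mathbb Q(i)$. For a variety, this says that the motive is mixed Tate.

**Theorem 1.3.** *The affine Springer fibres of $\gamma$, of every parahoric type, are Tate. If $\gamma$ is invertible, so are all the $X_w(\gamma)$.*

Over $\overline{\mathbb F}_p$, their whole homology therefore comes from higher Chow groups (§6.2).

The Newton polygon algorithm attaches to an integral $\gamma$ a finite tree labelled by slopes (§6.3). Let $\Lambda\subset F[\gamma]^\times$ be generated by one uniformizer of each field factor of $F[\gamma]$.

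**Theorem 1.4.** *If two elements, possibly over fields of different characteristics, admit the same Newton tree, then the spaces $\mathrm{Sp}_\gamma/\Lambda$ have the same Betti numbers. Every tree that occurs in characteristic $p$ also occurs over $\mathbb C$.*

**1.1.4. Earlier work.** Pavings by affine spaces are known for special families [LS, Pi]. Goresky, Kottwitz and MacPherson proved purity for equivalued elements [GKM].

The closest general result is due to Kivinen and Tsai [KT]. Building on a recursion of Waldspurger [Wa], they prove that point counts are polynomial in $q$ for tamely ramified elements. Such counts control only the alternating sum of the semisimplified cohomology groups.

Chen's preprint [Che] treats the dependence of the cohomology on root valuations by microlocal methods. Theorem 1.4 also covers wild elements and changes of characteristic.

Theorem 1.3 does not extend to all groups, by an example of Bernstein and Kazhdan [KL, Appendix].

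**1.1.5. Limits of the results.** We do not treat non-reduced spectral curves. We also make no claim of purity: the motives $\mathbb Q(i)[j]$ above are not asserted to satisfy $j=2i$.

### 1.2. About the proof

**1.2.1.** The Deligne–Lusztig reduction [DL] was applied to affine Lusztig varieties by He [He2]. Together with a theorem of He and Nie [HN], it reduces $X_w(\gamma)$ to products of varieties in which $\gamma$ has a single slope $r/h$ and shifts a chain of lattices.

In such a chain, $x$ and $\gamma$ play symmetric roles. A monomial $t$ in $x$ and $\gamma$ can then serve as a new uniformizer. Over $k((t))$ the rank is divided by $h$, and $\gamma$ is replaced by the unit $z=\gamma^h/x^r$. No root of $x$ is extracted, so the characteristic plays no part.

For a unit $z$, the varieties to be studied reduce to loci cut out by conditions linear in $z$. These do not change when a power series is subtracted from $z$. The subtraction creates new slopes, and we conclude by induction on the rank.

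**1.2.2.** The passage to Hitchin fibres follows the product formula of Laumon [La] and Ngô [Ng]. For reducible spectral curves, stability leads to truncated Springer fibres like those of [CL]. We show that these are Tate as well.

### 1.3. Organization of the article

Section 2 collects the properties of motives that we use. Theorem 1.3 is proved in Section 3 and extended to truncations in Section 4. Section 5 treats compactified Jacobians and proves Theorem 1.1. Section 6 contains the applications.

## 2. Tate motives

### 2.1. Conventions

**2.1.1.** The field $k$ is algebraically closed. We work in the stable $\infty$-category $\mathrm{DM}(k)$ of motives with rational coefficients; see [CD1, CD2] for the six operations and the $\ell$-adic realization.

For $\pi:X\to\operatorname{Spec}k$ separated of finite type, put $\omega_X=\pi^!\mathbb Q$ and $\mathbf M(X)=\pi_*\omega_X$. This Borel–Moore motive is compact, and it is the usual motive when $X$ is proper. It is covariant for proper maps and invariant under universal homeomorphisms. Subsets will therefore always carry their reduced structure.

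An *ind-variety* is an increasing union of closed subschemes $B$ that are separated of finite type. Its motive is $\operatorname{colim}\mathbf M(B)$.

**2.1.2.** Let $\mathcal T\subset\mathrm{DM}(k)$ be the smallest full stable subcategory containing all $\mathbb Q(i)$ and closed under colimits. It is closed under tensor products and direct summands. We call $X$ Tate if $\mathbf M(X)\in\mathcal T$.

The localization triangle, the Künneth formula, homotopy invariance and the projective bundle formula give the following rules.

- If two of $X$, a closed subset and its complement are Tate, so is the third.
- Products of Tate ind-varieties are Tate, and so are their open and closed subsets.
- An affine space bundle or a $\mathbb G_m$-torsor over a Tate base is Tate.
- If a projective bundle is Tate, so is its base.

### 2.2. Two lemmas

**Lemma 2.1.** *Let $H$ be a connected commutative affine algebraic group and $\Lambda$ a finitely generated free abelian group. Let $X\to Y$ be an $H\times\Lambda$-torsor, with $Y$ separated of finite type. If $X$ is a Tate ind-variety, then $Y$ is Tate.*

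*Proof.* The quotient $Y'=X/\Lambda$ is an $H$-torsor over $Y$, so it is of finite type. Let $\pi:X\to Y'$ be the projection.

Every closed subscheme $B\subset X$ of finite type is finite over $Y'$. The homotopy coinvariants of $\Lambda$ on $\operatorname{colim}_B\pi_*\omega_B$ are $\omega_{Y'}$. Both assertions can be checked étale locally on $Y'$, where $X=Y'\times\Lambda$. Pushing forward, we find that $\mathbf M(Y')$ is the object of homotopy coinvariants of $\mathbf M(X)$. Thus $Y'$ is Tate.

By dévissage we may now assume that $H$ is $\mathbb G_a$ or $\mathbb G_m$. In the first case $\mathbf M(Y')=\mathbf M(Y)(1)[2]$. In the second, $\mathbf M(Y')$ is the cone of a first Chern class $c:\mathbf M(Y)\to\mathbf M(Y)(1)[2]$. The cones of all powers of $c$ then lie in $\mathcal T$. Since $c$ is nilpotent, $\mathbf M(Y)$ is a shifted summand of one of them. ∎

**Lemma 2.2.** *Let $k=\overline{\mathbb F}_p$. For $T\in\mathcal T$, the map*
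$$\bigoplus_{i,j}\operatorname{Hom}(\mathbb Q(i)[j],T)\otimes\mathbb Q(i)[j]\longrightarrow T$$
*is an isomorphism. If $T$ is compact, it is a finite sum of motives $\mathbb Q(i)[j]$.*

*Proof.* The higher $K$-groups of $k$ are torsion, by Quillen's theorem. Hence $\operatorname{Hom}(\mathbb Q,\mathbb Q(i)[j])=0$ unless $i=j=0$. The cone of the map lies in $\mathcal T$ and receives no nonzero map from any $\mathbb Q(i)[j]$, so it vanishes. A compact object cannot be an infinite sum of nonzero objects. ∎

## 3. Affine Lusztig varieties

### 3.1. Setting

**3.1.1.** A *datum of rank $n$* is a triple $(K,x,y)$, where $K$ is a reduced algebra of dimension $n$ over $F=k((x))$, generated by an invertible element $y$. An invertible $\gamma$ as in §1.1.3 gives the datum $(F[\gamma],x,\gamma)$, and $F^n\simeq F[\gamma]$ as a module.

The algebra $K$ is a product of complete discretely valued fields $K_b$, its *branches*, with normalized valuations $v_b$. The *slope* of a branch is $v_b(y)/v_b(x)$. We write $K_\nu$ for the product of the branches of slope $\nu$, and $n_\nu=\dim_FK_\nu$. A *unit datum* is one whose only slope is $0$.

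**3.1.2.** A *flag* is a decreasing chain $L=(L_i)_{i\in\mathbb Z}$ of $\mathcal O$-lattices in $K$ with $\dim L_i/L_{i+1}=1$ and $L_{i+n}=xL_i$.

Let $\widetilde W$ be the group of bijections $w$ of $\mathbb Z$ with $w(i+n)=w(i)+n$, and let $\operatorname{len}$ be its length function. It contains the shift $\tau(i)=i+1$. For $n\ge2$, its simple reflection $s_i$ exchanges $i-1$ and $i$, periodically. The elements $s_1,\dots,s_{n-1}$ generate $\mathfrak S_n$.

We write $\operatorname{pos}(L,L')=w$ if there are vectors $e_i$, with $e_{i+n}=xe_i$, such that
$$L_i=\langle e_j:j\ge i\rangle,\qquad L_i'=\langle e_{w(j)}:j\ge i\rangle .$$
For $w_1,\dots,w_l\in\widetilde W$, put
$$X_{w_1,\dots,w_l}=X_{w_1,\dots,w_l}(K,x,y)=\{(L^0,\dots,L^l):\operatorname{pos}(L^{j-1},L^j)=w_j,\ L^l=yL^0\}.$$
For $l=1$ this is the affine Lusztig variety. It is empty unless
$$\sum_{i=0}^{n-1}(w(i)-i)=n\operatorname{val}_x(\det y).\tag{3.1}$$

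**3.1.3. Deligne–Lusztig reduction.** We use three standard operations.

(a) Two consecutive entries whose lengths add can be replaced by their product.

(b) The entries can be rotated, by $(L^0,\dots,L^l)\mapsto(L^1,\dots,L^l,yL^1)$.

(c) For a simple reflection $s$, the variety $X_{\dots,s,s,\dots}$ has a closed subset that is an $\mathbb A^1$-bundle over $X_{\dots,1,\dots}$. Its complement is a $\mathbb G_m$-torsor over $X_{\dots,s,\dots}$.

In (c), the middle flag runs through a projective line minus its two neighbours, and the two cases are whether these coincide or not.

**Lemma 3.1.** *Let $w\in\widetilde W$ and let $s$ be a simple reflection.*

1. *If $\operatorname{len}(sws)=\operatorname{len}(w)$, then $X_w\simeq X_{sws}$.*
2. *If $\operatorname{len}(sws)<\operatorname{len}(w)$, and $X_{sws}$ and $X_{sw}$ are Tate, then $X_w$ is Tate.*
3. *If $X_u$ is Tate for all $u\in\mathfrak S_n$, then $X_{u_1,\dots,u_l}$ is Tate for all $u_j\in\mathfrak S_n$.*

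*Proof.* For (1), if $sw<w$, then $X_w\simeq X_{s,sw}\simeq X_{sw,s}\simeq X_{sws}$. The case $ws<w$ is symmetric. In the remaining case $sws=w$.

For (2), apply (c) to $X_w\simeq X_{sws,s,s}$.

For (3), use (a) to replace the sequence by a word in simple reflections. If this word is not reduced, (a) allows us to make two equal letters adjacent, and (c) then shortens it. ∎

**3.1.4.** Write $w\to w'$ if $w'$ is obtained from $w$ by successive conjugations by simple reflections, none of which increases the length. We use two known results.

**(HN)** [HN], see also [He1, Theorem 2.3]. *For every $w\in\widetilde W$ we have $w\to u\sigma$, where, for some set $J$ of simple reflections generating a finite group $W_J$:*

- *$u\in W_J$;*
- *$\sigma$ has minimal length in $W_J\sigma$, and $\sigma J\sigma^{-1}=J$;*
- *$\operatorname{len}(\sigma^j)=j\operatorname{len}(\sigma)$ for all $j\ge0$.*

**(GP)** [GP, Theorem 1.1]. *For every $u\in\mathfrak S_n$ we have $u\to u'$ within $\mathfrak S_n$, with $u'$ of minimal length in its conjugacy class.*

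### 3.2. Separation of slopes

**Proposition 3.2.** *Let $w=u\sigma$ be as in (HN). Then $X_w$ is empty or*
$$X_w\simeq\prod_\nu X_{u_\nu\tau^{d_\nu}}(K_\nu,x,y).$$
*Here $d_\nu=\nu n_\nu$, and $u_\nu$ preserves every interval $[jm_\nu,(j+1)m_\nu)$, where $m_\nu=\gcd(n_\nu,d_\nu)$.*

*Proof.* Choose $N\ge1$ such that $\sigma^N$ is trivial modulo $n$, and write $\sigma^N(i)=i+Nn\,\nu(i)$. Put $\mathbb Z_\nu=\{i:\nu(i)=\nu\}$.

The orbits of $W_J$ on $\mathbb Z$ are intervals of length at most $n$, which we call blocks. They are permuted by $\sigma$, so $\nu(i)$ is constant on each block. Thus $u$ and $\sigma$ preserve each $\mathbb Z_\nu$.

Because lengths add, an inversion of $\sigma$ is an inversion of $\sigma^N$. Hence $\sigma$ is increasing on $\mathbb Z_\nu$.

Let $L\in X_w$. Each power of $\sigma$ permutes the simple roots of $J$, so it has minimal length in its $W_J$-coset. The multiplication rule for Bruhat cells then gives
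$$\operatorname{pos}(L,y^jL)\in W_J\sigma^j$$
for $j\ge0$. Exchanging the two flags gives the same for $j<0$.

For $0\ne v\in K$, let $o(v)$ be the largest $i$ with $v\in L_i$. If $\operatorname{pos}(L,gL)=w'$, then in an adapted basis $gv$ has a nonzero coefficient on $e_{w'(o(v))}$. Hence $o(gv)\le w'(o(v))$. It follows that
$$o(y^jv)\le\sigma^j(o(v))+n\qquad(j\in\mathbb Z).$$
For $v\in K_\nu$, the left side is $jn\nu+O(1)$. Letting $j$ tend to $+\infty$ and to $-\infty$, we obtain $o(v)\in\mathbb Z_\nu$.

The nonzero components of any vector along the $K_\nu$ thus have distinct orders. Therefore
$$L_i=\bigoplus_\nu(L_i\cap K_\nu),$$
and the chain $L_i\cap K_\nu$ jumps exactly at the indices in $\mathbb Z_\nu$.

Number each $\mathbb Z_\nu$ increasingly, with $0$ at the left end of a block. The flags that decompose in this way form a closed copy of the product of the flag varieties of the $K_\nu$. On it, relative positions are computed factor by factor. This gives the product decomposition.

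In the new numbering, $\sigma$ becomes $\tau^{d_\nu}$. The set of left ends of blocks contains $0$ and is invariant under translation by $n_\nu$ and $d_\nu$. It therefore contains $m_\nu\mathbb Z$, which proves the assertion on $u_\nu$. ∎

### 3.3. Change of uniformizer

**3.3.1.** Suppose that $(K,x,y)$ has a single slope $r/h$, in lowest terms with $h\ge1$. Fix integers $\lambda,\mu$, depending only on the slope, with $\lambda h+\mu r=1$. Put
$$t=x^\lambda y^\mu,\qquad z=y^hx^{-r}.$$
Then
$$x=t^hz^{-\mu},\qquad y=t^rz^\lambda.\tag{3.2}$$

On every branch, $v_b(z)=0$ and $v_b(t)=v_b(x)/h>0$. So $K$ is an algebra of dimension $m=n/h$ over $k((t))$. The subalgebra $k((t))[z]$ is closed and contains $x^{\pm1}$ and $y$, so it equals $K$. Thus $(K,t,z)$ is a unit datum of rank $m$.

**Proposition 3.3.** *Let $u\in\widetilde W$ preserve every interval $[jm,(j+1)m)$, and let $u_j\in\mathfrak S_m$ be the permutation it induces there. Then*
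$$X_{u\tau^{rm}}(K,x,y)\simeq X_{u_0,\,u_{-r},\,\dots,\,u_{-(h-1)r}}(K,t,z).$$

*Proof.* A flag $L$ in the left side satisfies
$$xL_{jm}=L_{(j+h)m},\qquad yL_{jm}=L_{(j+r)m}.$$
Hence $L_{jm}=t^jL_0$ and $zL_0=L_0$.

Let $E^j$ be the flag of $(K,t,z)$ that agrees with $L$ at the indices in $[jm,(j+1)m]$. All the $E^j$ refine the chain $(t^iL_0)_i$. By (3.2), the periodicity $L_{i+n}=xL_i$ and the condition on $\operatorname{pos}(L,yL)$ read
$$E^{j+h}=z^{-\mu}E^j,\qquad \operatorname{pos}(E^j,z^\lambda E^{j-r})=u_j.\tag{3.3}$$

Put $G^l=z^{\lambda l}E^{-rl}$ for $0\le l\le h$. Then
$$\operatorname{pos}(G^l,G^{l+1})=u_{-rl},\qquad G^h=z^{\lambda h+\mu r}G^0=zG^0.$$
So $(G^l)$ is a point of the right side.

Conversely, the flags of such a point share their member $G_0$ of index $0$, and $zG_0=G_0$. The integers $-rl$, for $0\le l<h$, represent all classes modulo $h$. So the first equation of (3.3) determines all the $E^j$, and the second then holds for all $j$.

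Set $L_i=E^j_i$ for $jm\le i\le(j+1)m$. These subspaces are $\mathcal O$-lattices, because $xt^jG_0\subset t^{j+1}G_0$. By (3.3) they form a point of the left side. The two constructions are inverse to each other and apply to families of lattices. ∎

**Corollary 3.4.** *Let $(K,x,y)$ be any datum, and let $(K_\nu,t_\nu,z_\nu)$ be the unit data attached to its slopes, of ranks $m_\nu$. Suppose that $X_u(K_\nu,t_\nu,z_\nu)$ is Tate for all $\nu$ and all $u\in\mathfrak S_{m_\nu}$. Then $X_w(K,x,y)$ is Tate for all $w\in\widetilde W$.*

*Proof.* By (HN), parts (1) and (2) of Lemma 3.1, and induction on the length, we may assume $w=u\sigma$. Apply Propositions 3.2 and 3.3 and Lemma 3.1(3). ∎

### 3.4. Translation

**Proposition 3.5.** *Let $(K,x,z)$ be a unit datum of rank $n$, and let $g\in\mathcal O$ be such that $y=z-g$ is invertible. If all $X_w(K,x,y)$ are Tate, then $X_u(K,x,z)$ is Tate for all $u\in\mathfrak S_n$.*

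*Proof.* By (GP) and Lemma 3.1, we may assume that $u$ has minimal length in its conjugacy class. If $u$ has $c$ cycles, this length is $n-c$, and $u$ is a product of distinct simple reflections $s_i$, with $i$ in a subset $T\subset\{1,\dots,n-1\}$.

Since the Dynkin diagram has no cycles, any two orderings of these reflections are related by rotations and commutations. By (a) and (b), we may thus take for $u$ their product $c_T$ in decreasing order.

Let $\varepsilon:\mathbb Z\to\{0,1\}$ be the characteristic function of $T+n\mathbb Z$. Consider
$$Y_T=\{L: zL_i\subset L_{i-\varepsilon(i)}\text{ for all }i\}.$$
Since $gL_i\subset L_i$, we may replace $z$ by $y$ in this definition. So $Y_T$ is the union of the $X_w(K,x,y)$ with $w(i)\ge i-\varepsilon(i)$ for all $i$. By (3.1), finitely many of these are nonempty. Hence $Y_T$ is Tate.

On the other hand, $zL_0=L_0$ on $Y_T$, because $z$ is a unit. So $w=\operatorname{pos}(L,zL)$ lies in $\mathfrak S_n$ and satisfies $w(i)\ge i-1$. Such a permutation equals $c_{T'}$, where $T'=\{i:w(i)=i-1\}$. Therefore
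$$Y_T=\bigsqcup_{T'\subset T}X_{c_{T'}}(K,x,z),$$
and the stratum $T'=T$ is open. Induction on $T$ finishes the proof. ∎

**Lemma 3.6.** *Let $(K,x,z)$ be a unit datum of rank $n\ge2$. There is $g\in\mathcal O$ such that $y=z-g$ is invertible and all the integers $m_\nu$ attached to $(K,x,y)$ are smaller than $n$.*

*Proof.* It suffices that $y$ have two distinct slopes or a non-integral slope.

Start from $g=0$. Suppose that $z-g$ has a single slope $\nu$, which is an integer. Replace $g$ by $g+cx^\nu$, where $c\in k$ is the residue of $(z-g)x^{-\nu}$ on one branch. This raises the valuation on that branch.

The new element $z-g$ is nonzero, since $n\ge2$. If it vanishes on some branch, adding a high power of $x$ makes it invertible with at least two slopes. Otherwise we stop or repeat. An infinite repetition would give $z\in\mathcal O$, contrary to $n\ge2$. ∎

### 3.5. Proof of Theorem 1.3

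**3.5.1.** We first prove, by induction on $n$, that $X_u$ is Tate for every unit datum of rank $n$ and every $u\in\mathfrak S_n$. For $n=1$, it is the discrete set $\mathbb Z$. For $n\ge2$, choose $g$ by Lemma 3.6. Corollary 3.4 and the induction hypothesis show that all $X_w(K,x,z-g)$ are Tate. Proposition 3.5 completes the induction.

Corollary 3.4 now shows that $X_w$ is Tate for every datum and every $w$.

**3.5.2.** Subtracting an element of $\mathcal O$ from $\gamma$ does not change its affine Springer fibres, so we may assume that $\gamma$ is invertible. The inverse image of such a fibre in the space of complete flags is a union of varieties $X_w(\gamma)$, finite by (3.1). It is therefore Tate. It is also a tower of projective bundles over the fibre, so the fibre is Tate. ∎

**3.5.3. Example.** Let $\gamma^2=x^3$ and $n=2$. The Iwahori fibre is the union of the $X_w$ for which $(w(0),w(1)-1)$ is a pair of non-negative integers with sum $6$.

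- The pair $(3,3)$ gives one point in each degree.
- The even pairs give nothing, by Proposition 3.2.
- The pairs $(1,5)$ and $(5,1)$ each give an affine line in each degree, by (c).

This agrees with the known description as two projective lines meeting in a point.

## 4. Truncated Springer fibres

### 4.1. Statement

Let $K$ now be the product of finitely many data $(K_v,x_v,y_v)$ with $y_v$ integral. Put $R=\prod_vk[[x_v]][y_v]$, with normalization $\tilde R$. The ind-variety $X$ of $R$-lattices in $K$ is a product of affine Springer fibres, so it is Tate.

Partition the branches into nonempty classes indexed by a set $I$. For $S\subset I$, let $K_S$ be the product of the corresponding branches, and put
$$d_S(L)=[L\cap K_S:\tilde R\cap K_S]\in\mathbb Z,$$
where the bracket denotes relative length. Each $d_S$ is upper semicontinuous, $d_I$ is locally constant, and
$$d_S+d_{S'}\le d_{S\cap S'}+d_{S\cup S'}.\tag{4.1}$$

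For $\xi\in\mathbb Q^I$, write $\xi_S=\sum_{i\in S}\xi_i$, and assume $\xi_I\in\mathbb Z$.

**Proposition 4.1.** *The ind-variety*
$$X^\xi=\{L:d_I(L)=\xi_I,\ d_S(L)\le\xi_S\text{ for all }S\}$$
*is Tate.*

### 4.2. Proof

**Lemma 4.2.** *Let $\emptyset\subsetneq S_1\subsetneq\dots\subsetneq S_l=I$, and let $a_1,\dots,a_l$ be integers. Then*
$$W=\{L: d_I(L)=a_l,\ d_{S_j}(L)\ge a_j\text{ for }j<l\}$$
*is Tate.*

*Proof.* We use induction on $l$, for all $K$ at once. For $l=1$, the set $W$ is open and closed in $X$.

Let $l>1$ and $S=S_{l-1}$. Dropping the condition on $S$ gives a Tate ind-variety $W'$ in which $W$ is closed. The complement is exhausted by its closed subsets $\{a\le d_S<a_{l-1}\}$. It therefore suffices to show that each $W'\cap\{d_S=a\}$ is Tate.

Send $L$ to the pair $(L',L'')$, where $L'=L\cap K_S$ and $L''$ is the image of $L$ in $K_{I\setminus S}$. The lattice $L'$ ranges over a locus of the same form as $W$, with a chain of length $l-1$. The lattice $L''$ ranges over the $R$-lattices of a fixed relative length. So the space of pairs is Tate.

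The fibre over $(L',L'')$ is $\operatorname{Hom}_R(L'',K_S/L')$. Its factor at $v$ is
$$\operatorname{ad}(y_v)^{-1}(H)/H,\qquad H=\operatorname{Hom}_{k[[x_v]]}(L_v'',L_v').$$
Here $\operatorname{ad}(y_v)$ is invertible on $H[1/x_v]$, because the characteristic polynomials of $y_v$ on the two summands are coprime. The dimension of the factor is the valuation of their resultant, which does not depend on $(L',L'')$. As in [KL], we obtain a vector bundle over the space of pairs. ∎

*Proof of Proposition 4.1.* We work in the Tate ind-variety $\{d_I=\xi_I\}$. Let $U_S$ be the closed subset $\{d_S>\xi_S\}$. We must show that $U=\bigcup_SU_S$ is Tate.

Let $\Delta$ be the simplicial complex of chains of nonempty proper subsets of $I$. For a simplex $\sigma$, the set $U_\sigma=\bigcap_{S\in\sigma}U_S$ is Tate by Lemma 4.2. It is enough to prove that
$$\operatorname*{hocolim}_{\sigma\in\Delta}\mathbf M(U_\sigma)\longrightarrow\mathbf M(U)\tag{4.2}$$
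is an isomorphism.

For $L\in U$, let $\Delta_L$ be the full subcomplex on the vertices $S$ with $L\in U_S$. Filter $U$ by the finitely many loci on which $\Delta_L$ is constant. On such a locus, (4.2) is its motive tensored with the augmentation of the chain complex of $\Delta_L$. So it suffices to show that $\Delta_L$ is contractible.

The rays through the characteristic vectors of the sets $S$ realize $\Delta$ as the sphere of $\mathbb R^I/\mathbb R(1,\dots,1)$. Extend $S\mapsto d_S(L)-\xi_S$ linearly on each simplicial cone. By (4.1), this extension is concave [Lo].

The set where it is positive is a nonempty convex cone not containing the origin. Its image in the sphere is therefore contractible. This image retracts by deformation onto $\Delta_L$, by shrinking the coordinates at the other vertices to zero. ∎

## 5. Compactified Jacobians

In this section $k=\overline{\mathbb F}_p$. We replace schemes by their perfections, which does not change motives. Quotients are taken as étale sheaves on perfect schemes.

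### 5.1. A product decomposition

**5.1.1.** Let $Z$ be a connected reduced projective curve with planar singularities. Let $\tilde Z$ be its normalization and $I$ its set of irreducible components. Fix $\xi\in\mathbb Q^I$ with $\xi_I\in\mathbb Z$ and $\xi_S\notin\mathbb Z$ for $\emptyset\ne S\subsetneq I$.

For a torsion-free sheaf $\mathcal F$ of rank one, let $\mathcal F_S$ be its largest subsheaf supported on the components in $S$. The sheaves with
$$\chi(\mathcal F)=\xi_I,\qquad \chi(\mathcal F_S)\le\xi_S\ \text{ for all }S$$
are simple, and they have a projective fine moduli space $\bar J$ [Es, MRV].

Let $P$ be the identity component of $\operatorname{Pic}(Z)$ and $P^{\rm aff}$ its affine part, so that $P/P^{\rm aff}=\mathrm{Jac}(\tilde Z)$. Over $\overline{\mathbb F}_p$ there is an abelian subvariety $A\subset P$ such that $A\times P^{\rm aff}\to P$ is an isogeny [Ar].

**Theorem 5.1.** *There are a Tate projective variety $J^\flat$ and a finite étale Galois covering*
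$$A\times J^\flat\longrightarrow\bar J.$$
*Its group $\Gamma$ acts diagonally, and by translations on $A$.*

The proof occupies §§5.1.2–5.1.4.

**5.1.2.** Choose a finite set $\Sigma\subset Z$ containing the singular points and meeting every component. Put $R=\prod_{v\in\Sigma}\widehat{\mathcal O}_{Z,v}$, with total ring of fractions $K$. By Weierstrass preparation, we are in the setting of §4.1.

For $L\in X$, let $\mathcal F_L$ be the sheaf obtained by gluing $\mathcal O_{Z\setminus\Sigma}$ with $L$. Then
$$\chi((\mathcal F_L)_S)=d_S(L)+\sum_{i\in S}\chi(\mathcal O_{\tilde Z_i}).$$
So the locus $X^{\rm st}$ of lattices with $\mathcal F_L\in\bar J$ is Tate, by Proposition 4.1.

The group $\Pi=K^\times/R^\times$ acts on $X$. Its identity component $\Pi^0=\tilde R^\times/R^\times$ is affine, and $\Pi/\Pi^0$ is free of finite rank. For $\pi\in\Pi$, the sheaf $\mathcal F_{\pi R}$ is invertible, and $\mathcal F_{\pi L}=\mathcal F_{\pi R}\otimes\mathcal F_L$.

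**5.1.3.** We claim that
$$A\times P^{\rm aff}\times X^{\rm st}\longrightarrow\bar J,\qquad(\alpha,g,L)\longmapsto\alpha\otimes g\otimes\mathcal F_L\tag{5.1}$$
is a torsor under the group
$$\mathcal G=\{(\alpha,g,\pi)\in A\times P^{\rm aff}\times\Pi:\alpha\otimes g\otimes\mathcal F_{\pi R}\simeq\mathcal O_Z\}.$$

Let $\mathcal F$ be a family of sheaves in $\bar J$ over a perfect ring $B$. Perfect rings are seminormal, so an invertible $B((t))$-module is trivial étale locally on $B$ [BČ, Theorem 3.1.7]. We may thus trivialize $\mathcal F$ on the punctured formal neighbourhood of $\Sigma$.

Formal gluing then gives $\mathcal F\simeq\mathcal N\otimes\mathcal F_L$ with $\mathcal N$ invertible. After acting by an element of $\Pi$, the bundle $\mathcal N$ has degree zero on each component. So (5.1) is étale locally surjective.

An isomorphism $\mathcal N\otimes\mathcal F_L\simeq\mathcal N'\otimes\mathcal F_{L'}$ is unique up to a scalar, because these sheaves are simple. It trivializes $\mathcal N\otimes\mathcal N'^{-1}$ off $\Sigma$. Hence there is a unique $\pi\in\Pi$ with $\mathcal N\otimes\mathcal N'^{-1}\simeq\mathcal F_{\pi R}$ and $L'=\pi L$. This proves the claim.

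**5.1.4.** Let $\Gamma$ and $\Pi'$ be the image and kernel of $\mathcal G\to A$. The image of $\Gamma$ in $P/P^{\rm aff}$ is generated by finitely many points, since $\Pi^0$ maps into $P^{\rm aff}$. These points are torsion, and $A\cap P^{\rm aff}$ is finite. Hence $\Gamma$ is finite.

The group $\Pi'$ is the inverse image of $P^{\rm aff}$ in $\Pi$. So $\Pi'\simeq\Pi^0\times\Lambda'$, with $\Lambda'$ free of finite rank. Put
$$J^\flat=(P^{\rm aff}\times X^{\rm st})/\Pi'.$$
By §5.1.3, $A\times J^\flat\to\bar J$ is a $\Gamma$-torsor of the stated form. In particular $J^\flat$ is projective. The variety $P^{\rm aff}$ is a product of copies of $\mathbb A^1$ and $\mathbb G_m$, so $J^\flat$ is Tate by Lemma 2.1. ∎

### 5.2. Proof of Theorem 1.1

**5.2.1.** Let $\varpi:Z=Z_a\to C$ be a reduced spectral curve. If it is disconnected, $M_a$ is empty. Otherwise the spectral correspondence [BNR, Sc] identifies $M_a$ with $\bar J$, for
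$$\xi_i=\frac{n_i}{n}\bigl(e+n(1-g_C)\bigr),$$
where $n_i$ is the degree of the $i$-th component over $C$. This $\xi$ satisfies the condition of §5.1.1, because $e$ is prime to $n$.

We prove a slightly more general statement.

**Proposition 5.2.** *Let $Q$ be an abelian variety with a morphism $\varphi:Q\to\operatorname{Pic}^e(C)$. Let $Y$ be the fibre product of $\varphi$ with the determinant $M_a\to\operatorname{Pic}^e(C)$. Then $\mathbf M(Y)\simeq\mathbf M(B)\otimes T$, where $B$ is an abelian variety and $T$ is a finite sum of motives $\mathbb Q(i)[j]$.*

*Proof.* For a line bundle $\mathcal N$ on $Z$, we have
$$\det\varpi_*(\mathcal N\otimes\mathcal F_L)=\operatorname{Nm}(\mathcal N)\otimes\det\varpi_*\mathcal O_Z\otimes\mathcal O_C\Bigl(\sum_{v\in\Sigma}[L_v:R_v]\,\varpi(v)\Bigr).$$
The norm is trivial on $P^{\rm aff}$, and the integers $[L_v:R_v]$ are locally constant. So on $A\times J^\flat$ the determinant has the form $(\alpha,j)\mapsto\operatorname{Nm}(\alpha)\otimes\delta(j)$, with $\delta$ locally constant.

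The morphism $\varphi$ is a translate of a homomorphism $\varphi_0$. Let $B$ be the identity component of the kernel of $\operatorname{Nm}-\varphi_0$ on $A\times Q$.

The pullback to $Y$ of the covering of Theorem 5.1 is then a finite disjoint union of products $B\times J_i$, where each $J_i$ is a connected component of $J^\flat$. The group $\Gamma$ permutes these products, by maps that are translations on $B$ and isomorphisms on the second factor.

A translation by a point of $B(k)$ acts trivially on $\mathbf M(B)$. Indeed, the point is killed by some integer $N$, and multiplication by $N$ is an automorphism of the rational motive. Therefore
$$\mathbf M(Y)\simeq\mathbf M(B)\otimes\Bigl(\bigoplus_i\mathbf M(J_i)\Bigr)^\Gamma,$$
and Lemma 2.2 applies to the second factor. ∎

**5.2.2.** If $\varphi$ is an isomorphism, then $Y=M_a$ and $B$ is isogenous to $\mathrm{Jac}(\tilde Z_a)$. If $Q$ is the point $\beta$, then $Y=N_a^\beta$ and $B$ is isogenous to $\mathrm{Prym}_a$. Isogenous abelian varieties have the same rational motive, so Theorem 1.1 follows. ∎

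## 6. Applications

### 6.1. The action of Frobenius

**6.1.1. Proof of Corollary 1.2.** Let $Y$ be as in Proposition 5.2 and defined over $\mathbb F_q$. The isomorphism $\mathbf M(Y)\simeq\mathbf M(B)\otimes T$ descends to some $\mathbb F_{q^m}$.

The Frobenius of that field acts semisimply on the cohomology of $B$, by Weil's theorem, and by scalars on Tate twists. Thus the $m$-th power of Frobenius is semisimple on $H^j(Y,\mathbb Q_\ell)$, and so is Frobenius itself.

Now take for $\varphi$ the Lang covering of $\operatorname{Pic}^e(C)$. Then $H^j(M_a,\mathcal L_\chi)$ is a Frobenius-stable summand of $H^j(Y,\overline{\mathbb Q}_\ell)$. This proves (1).

The Chow–Künneth decomposition of $B$ [DM] and the splitting of $T$ give idempotents $e_j\in\operatorname{End}(\mathbf M(Y))$ that realize, for every $\ell$, the projection onto degree $j$. Let $\phi$ be the endomorphism of $\mathbf M(Y)$ induced by the Frobenius morphism. The categorical trace of $\phi^re_j$ lies in $\operatorname{End}(\mathbb Q)=\mathbb Q$, and for every $\ell$ it equals
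$$(-1)^j\operatorname{tr}\bigl(\phi^r\mid H^j(Y,\mathbb Q_\ell)\bigr).$$
So the characteristic polynomial has rational coefficients independent of $\ell$. Its roots are algebraic integers by [SGA 7, XXI, §5]. This proves (2). ∎

**6.1.2. Remark.** The comparison theorem of [Ch, §1.2] identifies the semisimplifications of two pure graded perverse sheaves. These sheaves are geometrically semisimple, so their stalks have the same semisimplification in each degree. At points with reduced spectral curve, Corollary 1.2 shows that the stalks themselves are isomorphic as Frobenius modules.

### 6.2. Algebraic cycles

For an ind-variety, Chow groups and homology are taken as colimits over closed subvarieties.

**Corollary 6.1.** *Let $X$ be an affine Springer fibre as in Theorem 1.3, over $\overline{\mathbb F}_p$. The cycle class maps give isomorphisms*
$$\bigoplus_i\mathrm{CH}_i(X,j-2i)\otimes\mathbb Q_\ell(i)\xrightarrow{\ \sim\ }H_j(X,\mathbb Q_\ell).$$
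*In particular, every Tate class in $H_{2i}(X,\mathbb Q_\ell(-i))$ is a linear combination of cycle classes, and a homologically trivial cycle is torsion in the Chow group. The homology of $X$ is pure if and only if it is spanned by algebraic cycles.*

*Proof.* We have $\operatorname{Hom}(\mathbb Q(i)[j],\mathbf M(X))=\mathrm{CH}_i(X,j-2i)\otimes\mathbb Q$. Apply the $\ell$-adic realization to Lemma 2.2. Each higher cycle is defined over a finite field, so the summand of index $i$ has weight $-2i$. The remaining assertions follow. ∎

### 6.3. Independence of the ground field

**6.3.1. Newton trees.** A *Newton tree* is either a leaf, or a finite nonempty family $(\nu_i,\theta_i)$, where the $\nu_i\ge0$ are distinct rational numbers and the $\theta_i$ are Newton trees.

A unit datum $(K,x,z)$ *admits* the leaf if its rank is one. It admits $(\nu_i,\theta_i)_i$ if, for some $g\in\mathcal O$:

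- $z-g$ is invertible, with slopes exactly the $\nu_i$;
- the unit datum attached to $K_{\nu_i}$ in §3.3.1 admits $\theta_i$, for every $i$.

By Lemma 3.6, every unit datum admits a tree. An integral $\gamma$ admits $\theta$ if $(F[\gamma],x,\gamma+c)$ is a unit datum admitting $\theta$ for some $c\in k$.

**6.3.2. Families.** A datum admitting $\theta$ is recovered from one power series at each vertex: the unit $z$ at a leaf, and the series $g$ at any other vertex.

Indeed, $K=\prod_bk((t_b))$, with one factor for each leaf. Moving towards the root, formulas (3.2) give $x$ and $y$ from $t$ and $z$, and the next unit is $y+g(x)$. The only constraint is that the constant terms of these successive units be nonzero on every branch. One more unit series at each leaf specifies the generators of $\Lambda$.

This construction makes sense over any ring $B$ in which those finitely many constant terms are invertible. Each successive uniformizer then has an invertible leading coefficient on every branch. So the algebra at each vertex is finite free over the corresponding Laurent series ring, and every geometric fibre is a datum admitting $\theta$.

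Two data admitting $\theta$ over the same field are fibres of a family over an open subset of the affine line: interpolate the series linearly. A datum in characteristic $p$ is the special fibre of a family over the Witt ring $W(k)$: lift the coefficients. Finally, the constraints can always be met over $\mathbb C$.

**6.3.3. Proof of Theorem 1.4.** Consider one of these families, over a base $S$ on which $\ell$ is invertible.

The group $\Lambda$ acts freely on flags, and a subset of finite type meets only finitely many of its translates. Both facts follow by considering the valuations of the projections of $L_0$ to the branches. Hence a locally closed $\Lambda$-stable subset, covered by the translates of one subset of finite type, has as quotient a separated algebraic space $\pi:Y\to S$ of finite type. Call such a subset *lisse* if all $R^j\pi_!\mathbb Q_\ell$ are lisse. We use the same term for spaces of lattices or of sequences of flags.

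We run the argument of Section 3 along the tree $\theta$, with "lisse" in place of "Tate". All its constructions commute with $K^\times$, and each holds over $S$.

- The operations of §3.1.3, the isomorphism of Proposition 3.3 and the stratifications of Proposition 3.5 are defined over $S$.
- The map of Proposition 3.2 is a closed immersion over $S$, and it is surjective because it is so on geometric fibres. It respects the decomposition of $\Lambda$ by slopes.
- At a leaf, the quotient is $S$ itself.

The finiteness condition passes through each of these steps. So does lisseness, by the localization and Gysin sequences and the Künneth and projective bundle formulas. Thus the family of the $\mathrm{Sp}_\gamma$ is lisse.

The base $S$ is connected, so the Betti numbers of $\mathrm{Sp}_\gamma/\Lambda$ are constant on it. They are also unchanged by extension of algebraically closed fields. The families of §6.3.2 now give the theorem. ∎

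## References

[Ar] S. Arima, *Commutative group varieties*, J. Math. Soc. Japan 12 (1960).

[BČ] A. Bouthier, K. Česnavičius, *Torsors on loop groups and the Hitchin fibration*, Ann. Sci. Éc. Norm. Supér. 55 (2022).

[BNR] A. Beauville, M. S. Narasimhan, S. Ramanan, *Spectral curves and the generalised theta divisor*, J. reine angew. Math. 398 (1989).

[CD1] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

[CD2] D.-C. Cisinski, F. Déglise, *Étale motives*, Compos. Math. 152 (2016).

[Ch] P.-H. Chaudouard, *Comptage de fibrés de Hitchin pour le groupe SL(n)*, arXiv preprint, 2025.

[Che] Z. Chen, *On the dependence of the affine Springer fibers on the root valuation datum*, arXiv preprint, 2024.

[CL] P.-H. Chaudouard, G. Laumon, *Le lemme fondamental pondéré I*, Compos. Math. 146 (2010).

[dCHL] M. A. de Cataldo, T. Haines, L. Li, *Frobenius semisimplicity for convolution morphisms*, Math. Z. 289 (2018).

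[DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[DM] C. Deninger, J. Murre, *Motivic decomposition of abelian schemes and the Fourier transform*, J. reine angew. Math. 422 (1991).

[Es] E. Esteves, *Compactifying the relative Jacobian over families of reduced curves*, Trans. Amer. Math. Soc. 353 (2001).

[GKM] M. Goresky, R. Kottwitz, R. MacPherson, *Purity of equivalued affine Springer fibers*, Represent. Theory 10 (2006).

[GP] M. Geck, G. Pfeiffer, *On the irreducible characters of Hecke algebras*, Adv. Math. 102 (1993).

[He1] X. He, *Geometric and homological properties of affine Deligne–Lusztig varieties*, Ann. of Math. 179 (2014).

[He2] X. He, *On affine Lusztig varieties*, arXiv preprint, 2023.

[HN] X. He, S. Nie, *Minimal length elements of extended affine Weyl groups*, Compos. Math. 150 (2014).

[HPL] V. Hoskins, S. Pepin Lehalleur, *On the Voevodsky motive of the moduli space of Higgs bundles on a curve*, Selecta Math. 27 (2021).

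[KL] D. Kazhdan, G. Lusztig, *Fixed point varieties on affine flag manifolds*, with an appendix by J. Bernstein and D. Kazhdan, Israel J. Math. 62 (1988).

[KT] O. Kivinen, C.-C. Tsai, *Shalika germs for tamely ramified elements in GL(n)*, arXiv preprint, 2022.

[La] G. Laumon, *Fibres de Springer et jacobiennes compactifiées*, in Algebraic geometry and number theory, Progr. Math. 253, 2006.

[Lo] L. Lovász, *Submodular functions and convexity*, in Mathematical programming: the state of the art, Springer, 1983.

[LS] G. Lusztig, J. M. Smelt, *Fixed point varieties on the space of lattices*, Bull. London Math. Soc. 23 (1991).

[MO] S. Mozgovoy, R. O'Gorman, *Counting twisted Higgs bundles*, Math. Res. Lett. 29 (2022).

[MRV] M. Melo, A. Rapagnetta, F. Viviani, *Fine compactified Jacobians of reduced curves*, Trans. Amer. Math. Soc. 369 (2017).

[Ng] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).

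[Pi] J. Piontkowski, *Topology of the compactified Jacobians of singular curves*, Math. Z. 255 (2007).

[Sc] D. Schaub, *Courbes spectrales et compactifications de jacobiennes*, Math. Z. 227 (1998).

[SGA 7] P. Deligne, N. Katz, *Groupes de monodromie en géométrie algébrique II*, Lecture Notes in Math. 340, 1973.

[Wa] J.-L. Waldspurger, *Sur les germes de Shalika pour les groupes linéaires*, Math. Ann. 284 (1989).
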